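\documentclass[12pt]{amsart}

\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\calclayout

\newcommand{\w}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Crit}{Crit}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{mainTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

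\begin{document}

\title{Weinstein domains around singular isotropic subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact subanalytic isotropic subset $A$ of a real analytic symplectic manifold has a neighbourhood $W$ which is a Weinstein domain, and for which $W\setminus A$ is the negative half of the symplectization of $\partial W$. The completion of $W$ depends only on the symplectic germ along $A$. It follows that a Liouville manifold with a subanalytic isotropic skeleton is symplectomorphic to a Weinstein manifold. We also construct topological ribbons for all compact subanalytic Legendrians, and answer two questions of Karshon, Tukachinsky, and Zimhony for the stratified subspaces that they study.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Skeleta and their neighbourhoods}

A closed Lagrangian submanifold is the skeleton of a Weinstein domain, namely a small cotangent disc bundle around it. Whether singular Lagrangians have such neighbourhoods has been asked in several forms.

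Karshon, Tukachinsky, and Zimhony prove that the symplectic form is exact near a large class of stratified Lagrangians. They ask when some neighbourhood is a Liouville or a Weinstein domain, and when the Lagrangian is its skeleton \cite[Questions~6.4 and~6.5]{KTZ}. Eliashberg asks which compact sets are skeleta, and whether a Whitney stratified Liouville skeleton is also a Weinstein skeleton \cite[Problem~1.3]{E}. In contact geometry, Shende asks which singular Legendrians have a \emph{ribbon}, that is, a Liouville hypersurface of which they are the skeleton \cite[Question~3.6]{Sh}. See also \cite[Section~1.3]{GPS}.

There are local obstructions. Four semialgebraic arcs through a point of $\R^2$ need not lie in any skeleton \cite[Remark~1.2]{E}. Pardon observed that a union of Legendrian arcs need not lie in any smooth hypersurface \cite[Section~3.1]{Sh}. We show that for subanalytic sets all obstructions, local and global, disappear once the Liouville form is allowed to be singular along the set itself.

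\subsection{Results}

\begin{definition}\label{def:skeleton}
Let $(W,\lambda)$ be a Liouville domain. A compact subset $A$ of its interior is a \textbf{generalized skeleton} if there exists a smooth function $F$ on $W\setminus A$, vanishing near $\partial W$, such that the Liouville flow of $\lambda+dF$ defines a diffeomorphism
\[
(-\infty,0]\times\partial W\longrightarrow W\setminus A.
\]
\end{definition}

The usual skeleton is the case $F=0$. In general, the sets $A\cup\bigl((-\infty,r]\times\partial W\bigr)$ form a basis of neighbourhoods of $A$, and the complement of $A$ has a concave cylindrical end.

A subanalytic set is \emph{isotropic} if the strata of some subanalytic stratification are isotropic. A $1$-form $\lambda$ is \emph{exact on $A$} if there is a continuous $f:A\to\R$ with $df=\lambda$ on each stratum. Our main result is the following.

\begin{mainTheorem}\label{thm:existence}
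Let $A$ be a compact isotropic subset of a symplectic manifold $(M,\w)$. Assume that either
\begin{enumerate}[(a)]
\item $(M,\w)$ is real analytic and $A$ is subanalytic, or
\item $A$ is a stratified subspace that is smoothly locally trivial with conical fibers.
\end{enumerate}
Then every neighbourhood of $A$ contains a Weinstein domain $(W,\lambda)$, with $d\lambda=\w$ and $\lambda$ exact on $A$, of which $A$ is a generalized skeleton. Moreover, $W$ deformation retracts onto $A$.
\end{mainTheorem}

Class (b) is the class of \cite{KTZ}; we recall it in Section~\ref{sec:conical}. In class (a) the singularities are arbitrary. They need not be isolated or quasi-homogeneous, and different sheets may be tangent to any order.

The neighbourhood is unique in the following sense. We write $\widehat W$ for the completion of $W$.

\begin{mainTheorem}\label{thm:uniqueness}
For $i=0,1$, let $A_i$ be a generalized skeleton of a Liouville domain $(W_i,\lambda_i)$. Let $G$ be a symplectomorphism between neighbourhoods of $A_0$ and $A_1$ such that $G(A_0)=A_1$ and $G^*\lambda_1-\lambda_0$ is exact. Then there exists an exact symplectomorphism $\widehat W_0\to\widehat W_1$ that agrees with $G$ near $A_0$.
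\end{mainTheorem}

Two primitives of $\w$ that are exact on $A$ differ near $A$ by an exact form (Lemma~\ref{lem:potentials}). So every $A$ as in Theorem~\ref{thm:existence} determines a Weinstein manifold $\widehat W(A)$, up to exact symplectomorphisms that are the identity near $A$. For a closed Lagrangian submanifold it is the cotangent bundle. We do not prove uniqueness up to Weinstein homotopy.

For the Lagrangians to which the coisotropic normal form theorem of \cite{KTZ} applies, the Liouville form can be taken smooth.

\begin{mainTheorem}\label{thm:conical}
Let $A\subset(M,\w)$ be a compact Lagrangian stratified subspace that is smoothly locally trivial with conical fibers and strongly coisotropic. Then every neighbourhood of $A$ contains a Weinstein domain $(W,\lambda)$, with $d\lambda=\w$, whose skeleton is $A$ and whose Liouville field is tangent to the strata.
\end{mainTheorem}

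Example~\ref{ex:triangles} shows that Theorem~\ref{thm:conical} fails without the strongly coisotropic assumption. Generalized skeleta are therefore needed in both cases of Theorem~\ref{thm:existence}.

Our last result is the contact version of Theorem~\ref{thm:existence}.

\begin{mainTheorem}\label{thm:ribbon}
Let $\alpha$ be a real analytic contact form, and let $\Lambda$ be a compact subanalytic set on whose strata $\alpha$ vanishes. Then every neighbourhood of $\Lambda$ contains a compact topological hypersurface with boundary $R$, with $\Lambda\subset R\setminus\partial R$, such that
\begin{enumerate}
\item $R\setminus\Lambda$ is smooth, and $d\alpha$ is symplectic on it;
\item the Liouville field of $\alpha|_{R\setminus\Lambda}$ points outward along $\partial R$, and all its backward trajectories tend to $\Lambda$;
\item $R$ can be made into a smooth Weinstein hypersurface by a change inside an arbitrarily small neighbourhood of $\Lambda$.
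\end{enumerate}
\end{mainTheorem}

By Pardon's example, $R$ cannot in general be smooth along $\Lambda$.

\subsection{Applications}

\subsubsection{Existing neighbourhood theorems}

The closest earlier results concern singularities with prescribed local models. \'Alvarez-Gavela, Eliashberg, and Nadler \cite{AGEN} treat Weinstein thickenings of arboreal Lagrangians and prove their uniqueness. Pinwheels, mutation configurations, and other examples with explicit models are surveyed in \cite[Section~1.3]{KTZ}. The theorems of \cite{KTZ} identify symplectic germs, but do not produce convex neighbourhoods. For ribbons that are already given, Shende \cite[Lemma~3.4]{Sh} proves a uniqueness statement by nesting them in each other. Theorem~\ref{thm:uniqueness} combines this idea with the telescope argument of Eliashberg and Gromov \cite{EG}.

\subsubsection{New neighbourhood theorems}

Theorem~\ref{thm:existence} applies to any finite union of closed real analytic Lagrangians, however they intersect. It also applies to any compact complex Lagrangian subvariety of a holomorphic symplectic manifold, with the real part of the symplectic form. In particular, one can stretch the neck along such sets.

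It has the following consequence for Eliashberg's question on Liouville and Weinstein skeleta. Nothing is assumed about the dynamics of the Liouville flow on the skeleton.

\begin{cor}\label{cor:weinstein}
Let $(V,\lambda)$ be a Liouville domain with skeleton $A$. Assume that $A$ is subanalytic and isotropic, for some real analytic structure near $A$ in which $d\lambda$ is analytic. Then $\widehat V$ is exact symplectomorphic to the completion of a Weinstein domain.
\end{cor}
\begin{proof}
Take a Whitney stratification of $A$ as in Proposition~\ref{prop:subanalytic}. The Liouville flow preserves $A$, so it is tangent to the strata that are open in $A$. These are isotropic, so $\lambda$ vanishes on them. By Whitney (A) regularity, $\lambda$ vanishes on all strata. Take $W$ from Theorem~\ref{thm:existence}. By Lemma~\ref{lem:potentials}, Theorem~\ref{thm:uniqueness} applies to $V$ and $W$ with $G=\Id$.
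\end{proof}

Theorem~\ref{thm:uniqueness} also turns the coisotropic normal form theorem of \cite{KTZ} into a global statement. Let $A_0,A_1$ be as in Theorem~\ref{thm:conical}, and suppose that a stratified diffeomorphism between them preserves the symplectic forms on the Zariski tangents. That theorem gives a symplectomorphism of neighbourhoods taking $A_0$ to $A_1$. Hence $\widehat W(A_0)$ and $\widehat W(A_1)$ are exact symplectomorphic.

\subsection{Outline}

In Section~\ref{sec:regular}, we introduce a symplectic analogue of Whitney's condition (B) and prove that subanalytic isotropic sets have stratifications that satisfy it. In Section~\ref{sec:gauges}, we build Weinstein neighbourhoods by attaching handles in the manner of \cite{W2}, one dimension at a time. The Liouville field cannot be kept tangent to $A$. In place of tangency, the induction preserves the property that every characteristic of the boundary from $A$ to $A$ has positive action. In Section~\ref{sec:ends}, we prove Theorems~\ref{thm:existence} and~\ref{thm:uniqueness}. In Section~\ref{sec:conical}, we treat conical fibers and prove Theorem~\ref{thm:conical}. In Section~\ref{sec:ribbons}, we prove Theorem~\ref{thm:ribbon}.

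\section{Symplectically regular stratified subspaces}\label{sec:regular}

\subsection{Conventions}

The Liouville field $Z$ of a primitive $\lambda$ and the Hamiltonian field $X_H$ are defined by $\iota_Z\w=\lambda$ and $\iota_{X_H}\w=-dH$. Thus
\[
\lambda(X_H)=dH(Z).
\]
We write $\Phi_Z^t$ for the flow of $Z$. A \emph{Lyapunov function} is a Morse function $\phi$ with $d\phi(Z)\ge c(|Z|^2+|d\phi|^2)$ for some $c>0$. A Liouville domain is \emph{Weinstein} if it has a Lyapunov function for which the boundary is a regular level set \cite{CE}.

\begin{remark}\label{rem:standard}
We use two elementary facts.
\begin{enumerate}
\item Let $\phi$ be a Lyapunov function, and let $dH(Z)>0$ on a compact shell $\{t_1\le H\le t_2\}$. If $\chi$ decreases from $1$ to $0$ and $C$ is large, then $\chi(H)(\phi-C)+(1-\chi(H))H$ increases along $Z$ on the shell. So we may pass from $\phi$ to $H$ across the shell. In particular, we need not check that a Lyapunov function is constant on the boundary.
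\item Let $g$ be Lipschitz with $dg(X)\ge c$ almost everywhere, where $X$ is a smooth vector field, and let $c'<c$. By mollifying in charts and patching, $g$ can be approximated uniformly on compact sets by smooth functions $G$ with $dG(X)>c'$. We can keep $G=g$ near a compact set near which $g$ is smooth.
\end{enumerate}
\end{remark}

Stratified subspaces are as in \cite{KTZ}. They are closed, and we always assume that they are Whitney (B) regular and have isotropic strata. We write $A^d$ for the union of the strata of dimension $d$, and similarly $A^{\le d}$, $A^{<d}$, and so on. By \cite{Ma}, $A$ is Whitney (A) regular and locally contractible, each $A^{\le d}$ is closed, and $A^d$ is a closed submanifold of $M\setminus A^{<d}$.

\subsection{Potentials and action}

\begin{definition}
A \textbf{potential} for $A$ is a pair $(\lambda,f)$, where $\lambda$ is a primitive of $\w$ near $A$ and $f:A\to\R$ is continuous with $df=\lambda$ on each stratum. The \textbf{action} of a path $\gamma$ from $a\in A$ to $b\in A$, contained in the domain of $\lambda$, is
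\[
\A(\gamma)=\int_\gamma\lambda-f(b)+f(a).
\]
\end{definition}

\begin{lemma}\label{lem:potentials}
Any two potentials differ near $A$ by $(dF,F|_A)$, for a unique germ along $A$ of a smooth function $F$. If potentials exist near every point of $A$, then $A$ has a potential.
\end{lemma}
\begin{proof}
Near a point of $A$, write $\lambda'-\lambda=dF$. The function $f'-f-F$ is continuous on $A$ and locally constant on strata, so it takes countably many values. Since $A$ is locally connected, it is constant near the point, and we absorb the constant into $F$. This determines the germ of $F$, so the local germs patch.

Given local potentials $(\lambda_i,f_i)$, let $F_{ij}$ be the germ taking the $i$-th to the $j$-th. Let $\{\chi_j\}$ be a subordinate partition of unity and put $F_i=\sum_j\chi_jF_{ij}$. The potentials $(\lambda_i+dF_i,f_i+F_i)$ agree on overlaps, as germs along $A$.
\end{proof}

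In particular, the action of a short path does not depend on the potential.

\subsection{The regularity condition}

Let $Y$ be a submanifold contained in $A$, let $y\in Y$, and choose a chart around $y$. For $a\ne b$ in $A$ and $c$ in $Y$, all near $y$, put
\[
S(a,b)=\A([a,b]),\qquad D=\tfrac12\w_y(a-c,b-c),\qquad N=|a-b|\bigl(|a-c|+|b-c|\bigr),
\]
where $[a,b]$ is the straight segment. Thus $D$ is the symplectic area of the straight triangle $cab$, while $S$ is the area of a triangle whose sides $ca$ and $bc$ run inside $A$. The ratio $D/N$ is bounded.

\begin{definition}\label{def:regular}
\textbf{Condition $(\Omega)$} holds at $y\in Y$ if $S/N$ is bounded near $(y,y,y)$, and every limit $(\sigma,\tau)$ of $(S/N,D/N)$ along a sequence $(a,b,c)\to(y,y,y)$ satisfies
\[
\sign\sigma=\sign\tau\in\{-1,0,1\}.
\]
A stratified subspace is \textbf{$\w$-regular} if it has a potential and $(\Omega)$ holds at every point of every stratum.
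\end{definition}

A change of chart alters $S$ by $O(|a-b|^3)=o(N)$, alters $D$ by $o(N)$, and multiplies $N$ by a factor bounded above and below. So $(\Omega)$ does not depend on the chart.

\begin{lemma}\label{lem:secants}
Assume that $(\Omega)$ holds at $y\in Y$. As $a,b\in A$ and $c\in Y$ tend to $y$,
\begin{enumerate}
\item every limit of $(b-a)/|b-a|$ lies in $(T_yY)^\w$;
\item $S(c,b)=o(|b-c|^2)$;
\item $S(a,b)=O\bigl(|a-b|(|a-y|+|b-y|)\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (2), take $a=c$, so that $D=0$. For (3), take $c=y$. For (1), use a chart in which $Y$ is linear. Let $w$ be such a limit and let $v\in T_yY$ be a unit vector. Take $c^\pm=y\pm(|a-y|+|b-y|)^{1/2}v$. For these two choices, $D/N$ tends to $\mp\frac14\w_y(v,w)$. The ratio of the two values of $N$ tends to $1$, and $S$ does not depend on $c$. So along a subsequence the two limits $\sigma$ coincide, and $(\Omega)$ forces $\w_y(v,w)=0$.
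\end{proof}

Property (1) is related to the isotropy of normal cones in \cite[Chapter~VIII]{KS}. The comparison of signs in $(\Omega)$ is what will give convexity.

\subsection{Subanalytic isotropic sets}

We use the basic theory of subanalytic sets \cite{BM,DM}: stability under first-order definitions, definable choice, local conic structure, and Whitney stratification. We also use Stokes' formula for subanalytic chains \cite{P2}, and the following two results.
\begin{itemize}
\item \emph{Uniformization} \cite[Theorem~0.1]{BM}. A compact subanalytic set is the image of a compact analytic manifold under an analytic map.
\item \emph{Puiseux's theorem with parameters} \cite{P1}. Let $U$ be a subanalytic analytic manifold and $\zeta$ a map on $U\times(0,1)$ with bounded subanalytic graph. There are a non-empty open $U'\subset U$ and an integer $l\ge1$ such that $\zeta(y,t^l)$, for small $t>0$, extends analytically to a neighbourhood of $U'\times\{0\}$.
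\end{itemize}

\begin{proposition}\label{prop:subanalytic}
A compact subanalytic isotropic subset $A$ of a real analytic symplectic manifold has an $\w$-regular subanalytic stratification.
\end{proposition}
\begin{proof}
A $C^1$ map from a manifold into $A$ takes values locally in a single stratum on an open dense set, so it pulls $\w$ back to zero. In particular, all stratifications of $A$ are isotropic.

\emph{Potentials.} Take analytic Darboux coordinates centred at a point of $A$, and a closed ball $B$ so small that $A\cap B$ is subanalytically a cone. Let $\lambda=\frac12\w(x,dx)$. Define $f(a)$ by integrating $\lambda$ along a subanalytic path in $A\cap B$ from the centre to $a$. By Stokes' formula, this does not depend on the path. If $\psi$ uniformizes $A\cap B$, then $f\circ\psi$ is locally obtained by integrating the analytic form $\psi^*\lambda$ along segments, so it is analytic. The graph of $f$ is the image of $(\psi,f\circ\psi)$, so it is compact and subanalytic. Thus $f$ is continuous, and $(\lambda,f)$ is a local potential for every subanalytic stratification. Lemma~\ref{lem:potentials} gives a global potential.

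In these coordinates, $S(a,b)=\frac12\w(a,b)-f(b)+f(a)$ is subanalytic. Along analytic arcs $a(t),b(t)$ in $A$,
\begin{equation}\label{eq:variation}
\frac{d}{dt}S(a,b)=\w\Bigl(\frac{\dot a+\dot b}{2},\,b-a\Bigr).
\end{equation}

\emph{Condition $(\Omega)$ is generic.} Let $Y\subset A$ be a subanalytic analytic submanifold. The set of points of $Y$ where $(\Omega)$ fails is subanalytic. Suppose that it contains a non-empty open set $U\subset Y$.

By definable choice, there are subanalytic functions $\sigma:U\to[-\infty,\infty]$ and $\tau:U\to\R$ such that, at each point, $\sigma$ is infinite or $\sign\sigma\ne\sign\tau$, and a subanalytic map
\[
(a,b,c):U\times(0,1)\to A\times A\times Y
\]
with the following properties. We have $a\ne b$, the three points lie within distance $t$ of $y$, and $(S/N,D/N)\to(\sigma(y),\tau(y))$ as $t\to0$. After shrinking $U$ and replacing $t$ by a power, $a,b,c$ are analytic across $t=0$, where they equal $y$.

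The map $(y,t)\mapsto(c(y,t),t)$ is a local analytic diffeomorphism near $U\times\{0\}$, and it fixes this set pointwise. Use it as a change of variables, so that $c(y,t)=y$. After shrinking $U$ again, there are integers $m\ge k\ge1$ such that
\[
a-y=t^ka_1,\qquad b-y=t^kb_1,\qquad b-a=t^mw,
\]
where $(a_1,b_1)$ and $w$ are analytic and nowhere zero. Put $u=(a_1+b_1)/2$. Integrating \eqref{eq:variation} from $t=0$ gives
\[
S=t^{k+m}\Bigl(\frac{k}{k+m}\,\w(u,w)+O(t)\Bigr),
\]
while
\[
D=\tfrac12t^{k+m}\w(u,w),\qquad N=t^{k+m}|w|\bigl(|a_1|+|b_1|\bigr).
\]
So $S/N$ and $D/N$ extend continuously to $t=0$. Their values there are therefore unaffected by the change of variables, and equal $\sigma$ and $\tau$. We obtain $\sigma=\frac{2k}{k+m}\tau$, a contradiction.

\emph{Stratification.} We have shown that $(\Omega)$ fails only on a subanalytic subset of $Y$ of smaller dimension. The condition involves only $Y$ and $A$. Run the usual descending construction of a subanalytic Whitney stratification, and at each step also move the closure of this subset into the lower-dimensional part.
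\end{proof}

\section{Nested Weinstein neighbourhoods}\label{sec:gauges}

In this section $A$ is compact and $\w$-regular. Fix a potential $(\lambda_0,f_0)$, shrink $M$ to the domain of $\lambda_0$, and extend $f_0$ continuously to $M$.

\subsection{Convex gauges}

An \textbf{admissible form} on a subset of $M$ is a form $\lambda=\lambda_0+dF$, where the smooth function $F$ is part of the data. We write $f=f_0+F$, and call $\sup|f|$ the \textbf{size} of $\lambda$. Sizes are needed only for Theorem~\ref{thm:ribbon}. The action of a path can be computed from any such pair $(\lambda,f)$ defined along it.

To \emph{interpolate} admissible forms means to combine their functions $F$ by a partition of unity. Since $dH(X_H)=0$, interpolation by functions of $H$ preserves the condition $\lambda(X_H)>0$.

\begin{definition}
A \textbf{convex gauge} for $A^{\le d}$ is a continuous function $H:M\to[0,1]$ with $H^{-1}(0)=A^{\le d}$, smooth on $\{0<H<1\}$, such that for every $t\in(0,1)$ the set $W_t=\{H\le t\}$ is compact and the following hold.
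\begin{enumerate}[(G1)]
\item $t$ is a regular value of $H$ and of its restriction to each stratum of $A$.
\item $W_t$ is a Weinstein domain for some admissible form $\lambda^t$.
\item Every non-constant trajectory of $X_H$ in $\Sigma_t=\{H=t\}$ with both endpoints on $A$ has positive action.
\end{enumerate}
We also require that $e(t)\coloneqq\sup_{u\le t}\operatorname{size}(\lambda^u)$ tends to $0$ as $t\to0$.
\end{definition}

\begin{thm}\label{thm:gauge}
For every $d$, there exists a convex gauge for $A^{\le d}$.
\end{thm}

We argue by ascending recursion, starting from $H\equiv1$ for $d=-1$. For the rest of the section, $H$ is a convex gauge for $A^{<d}$.

\subsection{Prescribing a Liouville form along a subset}

The next lemma is a relative version of the characterization of contact type hypersurfaces by positivity of action \cite{Su,McD}.

\begin{lemma}\label{lem:extension}
Let $K=\{t_1\le H\le t_2\}$, where $0<t_1<t_2<1$, and let $P\subset A\cap K$ be compact. Let $\lambda$ and $\lambda'$ be admissible forms near $K$ and near $P$ respectively, both positive on $X_H$. Assume that $f'=0$ on $P$. Then there exists an admissible form near $K$ that is positive on $X_H$ and agrees with $\lambda'$ near $P$. Its size can be taken to exceed $2\operatorname{size}(\lambda)$ by arbitrarily little.
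\end{lemma}
\begin{proof}
We work on a slightly larger shell. Let $\Phi^\tau$ be the flow of $R=X_H/\lambda(X_H)$. Put $G_1=F'-F$, so that $dG_1(R)>-1$, and $G_1=-f$ on $P$. By (G3),
\begin{equation}\label{eq:chords}
\tau+G_1(\Phi^\tau x)-G_1(x)>0\qquad\text{if }\tau>0\text{ and }x,\Phi^\tau x\in P.
\end{equation}
We claim that there are $c\in(0,1)$ and a compact neighbourhood $P'$ of $P$ such that
\begin{equation}\label{eq:slack}
c\tau+G_1(\Phi^\tau x)-G_1(x)\ge0\qquad\text{if }\tau\ge0\text{ and }x,\Phi^\tau x\in P'.
\end{equation}
Otherwise, take counterexamples with $c\to1$ and $P'$ shrinking to $P$. Their times $\tau$ are bounded, because $G_1$ is. A positive limit of these times contradicts \eqref{eq:chords}, and the limit $0$ contradicts $dG_1(R)>-1$.

Let $C=\max_{P'}|G_1|$. Take a bump function $\chi$ supported in $P'$ and equal to $1$ near $P$. Put $G_2=\chi G_1-(1-\chi)C$ and
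\[
g(x)=\max_{\tau\ge0}\bigl(G_2(\Phi^{-\tau}x)-c\tau\bigr).
\]
The maximum is attained with $\tau\le2C/c$, so $g$ is Lipschitz. We have $|g|\le C$ and $g(\Phi^\tau x)\ge g(x)-c\tau$ for $\tau\ge0$. By \eqref{eq:slack}, $g=G_1$ where $\chi=1$. Remark~\ref{rem:standard}(2) gives a smooth $G$ close to $g$, equal to $G_1$ near $P$, with $dG(R)>-1$. The required form is $\lambda+dG$. For small $P'$, the constant $C$ is close to $\max_P|f|$, which gives the bound on the size.
\end{proof}

\subsection{A model around the strata of dimension $d$}

Put $Y=A^d$ and $s=H|_Y$. The sets $Y_t=\{s\ge t\}$ are compact for $t>0$. By (G1), $s$ is a proper submersion over $(0,1)$. So $\{s<1\}\cong B\times(0,1)$, where $B$ is a compact, possibly empty, manifold. We call $\{s<3/4\}$ the \emph{collar}.

Choose a Riemannian metric on $Y$, and a compatible Hermitian structure and unitary connection on $E=TY^\w/TY$, all of product form over the collar. Let $\pi:T^*Y\oplus E\to Y$ be the projection, denote points by $(q,p,z)$, and write $s$ also for $s\circ\pi$. Put
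\[
\Theta=p\,dq+\tfrac12\w_E(z,\nabla z).
\]
In a unitary frame with $\nabla=d+\Gamma$, we have $\Theta=\tilde p\,dq+\frac12\w_E(z,dz)$, where $\tilde p=p+\frac12\w_E(z,\Gamma z)$. So $(q,\tilde p,z)$ are Darboux coordinates for $d\Theta$. The difference $\tilde p-p$ is quadratic in $z$ and invariant under $z\mapsto e^{i\theta}z$. The Liouville field of $\Theta$ is $Z_\Theta=p\partial_p+\frac12z\partial_z$. Over the collar, let $p_s$ be the momentum dual to $s$. Then $X_s=-\partial_{p_s}$ and $X_{p_s}=\partial_s$.

By the isotropic neighbourhood theorem \cite{W1}, we may identify a neighbourhood $\T$ of $Y$ in $M\setminus A^{<d}$ with a fiberwise convex neighbourhood of the zero section.

\begin{lemma}
The identification can be chosen so that $\min(H,\frac12)=\min(s,\frac12)$ on $\T$.
\end{lemma}
\begin{proof}
Over the collar, put $H_\tau=(1-\tau)s+\tau H$. Along $Y$ we have $dp_s(X_{H_\tau})=-\partial_sH_\tau=-1$. So near the collar we can solve $dK_\tau(X_{H_\tau})=H-s$ with $K_\tau=0$ on $\{p_s=0\}$. Since $H=s$ on $Y$, the differential $dK_\tau$ vanishes at points of $Y$. Cut off $K_\tau$ between $s=2/3$ and $s=3/4$. Its Hamiltonian flow $\psi_\tau$ fixes $Y$, so it is defined near $Y$ for $\tau\in[0,1]$. Near $Y\cap\{s<2/3\}$ we have $\frac{d}{d\tau}(H_\tau\circ\psi_\tau)=0$, and hence $H\circ\psi_1=s$. Near the rest of $Y$, both functions exceed $1/2$. Compose the identification with $\psi_1$ and shrink $\T$.
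\end{proof}

The closed form $\Theta-\lambda_0$ restricts to $-df_0$ on $Y$. So $\Theta$ is admissible on $\T$, with $f_\Theta=0$ on $Y$. In the Darboux coordinates, $TY^\w=\{d\tilde p=0\}$, and $\Theta$ vanishes on the segment $[\pi(a),a]$. Lemma~\ref{lem:secants}(1),(2) give
\begin{equation}\label{eq:small}
|p|=o(|z|)\quad\text{and}\quad f_\Theta=o(|z|^2)\qquad\text{on }A\setminus Y,
\end{equation}
as the point approaches a compact subset of $Y$.

Let $h=\eta(|p|,|z|)$ be a smoothing of $\max(|p|/2,|z|)$. Precisely, $\eta$ is homogeneous of degree one, non-decreasing in each variable, and smooth away from the origin, and
\[
h=|z|\ \text{ if }|p|\le|z|,\qquad h=|p|/2\ \text{ if }|p|\ge4|z|.
\]
Euler's identity gives
\begin{equation}\label{eq:euler}
\Theta(X_h)=dh(Z_\Theta)\ge h/2\ge|z|/2.
\end{equation}
The functions $|p|$ and $|z|$ Poisson commute, so $X_h$ preserves both. Over the collar it also preserves $p_s$. Its projection to $Y$ has length $\partial_1\eta$, which is bounded. On $\{|p|<|z|\}$, it rotates $z$ with angular velocity $1/|z|$ and fixes $(q,p)$.

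We use the compact tubes
\[
T(t,\delta)=\pi^{-1}(Y_t)\cap\{h\le\delta\},
\]
always with $\delta$ so small that they lie in $\T$. The next lemma is where we use the signs in $(\Omega)$.

\begin{lemma}\label{lem:local}
For every $t_0>0$, the following holds for all small $\delta$. Let $\gamma$ be a non-constant path in $T(t_0,\delta)\setminus Y$ with endpoints on $A$. Assume that $\dot\gamma=\alpha X_s+\beta X_h$, where $\alpha,\beta\ge0$, and $\alpha=0$ wherever $s>1/4$. Then $\A(\gamma)>0$.
\end{lemma}
\begin{proof}
Suppose that there is a sequence of such paths, with $\delta\to0$ and $\A(\gamma)\le0$. We omit the index and pass to subsequences freely. Let $a,b$ be the endpoints. The function $r=|z|$ is constant along $\gamma$, and it is positive by \eqref{eq:small}. Put $\theta=r^{-1}\int\beta$ and $\hat\alpha=\int\alpha$. Since $\Theta(X_s)=0$, equations \eqref{eq:small} and \eqref{eq:euler} give
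\[
0\ge\A(\gamma)\ge\tfrac12\theta r^2+o(r^2).
\]
So $\theta\to0$. The length of $\pi\circ\gamma$ is $O(\theta r)$, so we may assume that the paths shrink to a point $y\in Y$.

If $s(y)>1/4$, then $\alpha=0$ and $|p|$ is constant along $\gamma$. Otherwise $\gamma$ lies over the collar, where $|p|^2-p_s^2$ is constant and $p_s$ is monotone along $\gamma$. In both cases, $|p|$ is largest at an endpoint. By \eqref{eq:small}, $\gamma$ lies in $\{|p|<|z|\}$. Hence $q$ is constant, and in the Darboux coordinates
\[
b-a=\bigl(0,\,-\hat\alpha\,ds,\,(e^{i\theta}-1)z(a)\bigr).
\]
This is non-zero, because $\gamma$ is non-constant and $\theta$ is small. Lemma~\ref{lem:secants}(1) gives $\hat\alpha=o(|b-a|)$. Therefore $\theta>0$ and $|b-a|=(1+o(1))\theta r$.

Take $c=\pi(a)=\pi(b)$. Then $D=\frac12r^2\sin\theta$ and $N=(2+o(1))\theta r^2$, so $D/N\to1/4$. By $(\Omega)$, eventually $S(a,b)>0$. But then
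\[
\A(\gamma)=S(a,b)+\int_\gamma\Theta-\int_{[a,b]}\Theta=S(a,b)+\tfrac12r^2(\theta-\sin\theta)>0,
\]
a contradiction.
\end{proof}

\subsection{A Liouville form on the handle}

\begin{lemma}\label{lem:handle}
Let $0<t_0\le1/16$. There exist $\delta>0$ and an admissible form $\lambda$ near $W_{3t_0}\cup T(t_0,\delta)$, with Liouville field $Z$, such that
\begin{enumerate}
\item $dH(Z)>0$ on $K=\{t_0/2\le H\le3t_0\}$;
\item $dh(Z)>0$ on $T(t_0,\delta)\setminus Y$, and $ds(Z)>0$ on $T(t_0,\delta)\cap\{s\le1/4\}$;
\item $f=0$ on $Y_{t_0}$, and $\lambda$ has size at most $2e(3t_0)+t_0$;
\item $Z$ has a Lyapunov function.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a Morse function $g$ on $Y$ that equals $s$ on $\{s\le1/2\}$. For a constant $\nu>0$, put
\[
\lambda'=\Theta-\nu\,d\langle p,\nabla g\rangle,\qquad Z'=Z_\Theta+\nu X_{\langle p,\nabla g\rangle}.
\]
This form is admissible, with $f'=0$ on $Y$. The field $Z'$ projects to $\nu\nabla g$, and $Z'(|z|^2)=|z|^2$ by rotation invariance. Give $p$ weight $2$ and $z$ weight $1$. The Poisson bracket of $\langle p,\nabla g\rangle$ with $|p|^2$ is a fiberwise polynomial of weight $4$ that vanishes at $p=0$. So it is $O(|p|^2+|p||z|^2)$ over $Y_{t_0}$. For small $\nu$ we obtain
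\[
Z'(|p|^2)\ge|p|^2-|z|^4\qquad\text{over }Y_{t_0}.
\]
Since $h$ depends on $|p|$ only where $|p|\ge|z|$, the field $Z'$ satisfies (2) for small $\delta$.

For $u\in[t_0/2,3t_0]$, the form $\lambda^u$, slightly extended, is positive on $X_H$ near $\Sigma_u$. Interpolating finitely many of these by functions of $H$ gives an admissible form near $K$ that is positive on $X_H$. Apply Lemma~\ref{lem:extension} to this form, $\lambda'$, and $P=Y\cap K$. Then interpolate with $\lambda^{t_0/2}$ in a thin shell just above $\Sigma_{t_0/2}$. The resulting form $\lambda$ equals $\lambda^{t_0/2}$ on $W_{t_0/2}$ and equals $\lambda'$ near $Y\cap\{t_0\le s\le3t_0\}$. For small $\delta$, it extends by $\lambda'$ over $T(t_0,\delta)$, and (1)--(3) hold.

By Remark~\ref{rem:standard}(1), there is a Lyapunov function on $W_{3t_0}$ that equals $H$ on $\{H\ge3t_0/4\}$. Extend it over the tube by
\[
\phi=g(q)+\chi(q)\bigl(|p|^2+|z|^2\bigr),
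\]
where $\chi$ vanishes on $\{s\le1/2\}$ and equals $1$ near the critical points of $g$. Near these points, $\phi$ is Morse and $d\phi(Z)\ge\nu|\nabla g|^2+|p|^2+\frac12|z|^2$. At the other points of $Y_{t_0}$ we have $d\phi(Z)=\nu|\nabla g|^2>0$. So (4) holds after decreasing $\delta$.
\end{proof}

\subsection{Construction step $d$}

Let $m(a,b)$ be a smoothing of the minimum. Precisely, $m$ is homogeneous of degree one, non-decreasing in each variable, and smooth for $a,b>0$, and it equals $\min(a,b)$ when $a\ge2b$ or $b\ge2a$.

Let $\eps:[0,1]\to[0,\eps(1)]$ be a homeomorphism that is smooth with positive derivative on $(0,1]$. Take it so small that
\[
\N=\bigl\{h\le\eps(\min(2s,1))\bigr\}
\]
is contained in $\T$. Put $k=\eps^{-1}\circ h$ and
\[
H'=\begin{cases}m(s,k)&\text{on }\N,\\ H&\text{elsewhere.}\end{cases}
\]
The set $\N\cup A^{<d}$ is compact. The two formulas agree where $s<1/2$ and $k\ge2s$, and both are at least $1/2$ on the rest of the frontier of $\N$ in $\T$. Also, $H'\le H$ near $A^{<d}$. It follows that $\min(H',1/4)$ is continuous, has zero set $A^{\le d}$, and is smooth on $\{0<H'<1/4\}$.

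Let $0<t\le1/8$, and write $W'_t=\{H'\le t\}$ and $\Sigma'_t=\{H'=t\}$. On $\N$ we have $k/2\le m(s,k)\le s$. Wherever $\partial m/\partial s\ne0$, we also have $s/2\le m(s,k)$. Therefore:
\begin{enumerate}[(P1)]
\item $W'_t\subset W_t\cup T(t,\eps(2t))$, and $H'=H$ near each point of $\Sigma'_t\setminus T(t,\eps(2t))$.
\item On $\Sigma'_t\cap\T$ we have $dH'=\alpha\,ds+\beta\,dh$, where $\alpha,\beta\ge0$ are not both zero, and $\alpha=0$ wherever $s>1/4$.
\end{enumerate}

\begin{proposition}\label{prop:step}
For every $t_0\in(0,1/16]$ there exists $\delta(t_0)>0$, independent of $\eps$, with the following property. If $t\in[t_0,2t_0]$ and $\eps(2t)\le\delta(t_0)$, then $H'$ satisfies \textup{(G1)--(G3)} at level $t$, with a form of size at most $2e(3t_0)+t_0$.
\end{proposition}
\begin{proof}
Fix $\lambda$ as in Lemma~\ref{lem:handle}, and a tube $T=T(t_0,\delta)$ on which Lemmas~\ref{lem:local} and~\ref{lem:handle} hold. We take $\delta(t_0)<\delta$.

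\emph{Property \textup{(G2)}.} By (P1), $\lambda$ is defined on $W'_t$. By (P1), (P2), and Lemma~\ref{lem:handle}(1),(2), we have $dH'(Z)>0$ on $\Sigma'_t$. So $t$ is a regular value of $H'$, and $(W'_t,\lambda)$ is a Weinstein domain.

\emph{Property \textup{(G1)}.} By (P1), only points in $T(t,\eps(2t))$ need to be checked. Suppose that the property fails at a sequence of such points, with $\eps(2t)\to0$. We may assume that they lie in one stratum, of dimension greater than $d$, and converge to $y\in Y_{t_0}$. We may also assume that the tangent spaces of the stratum converge, and that $z/|z|\to u$. By Whitney regularity and \eqref{eq:small}, the limit space contains $T_yY$ and $(0,0,u)$. Near these points $h=|z|$. After rescaling so that $\alpha+\beta=1$, a subsequence of the covectors in (P2) converges to $\alpha\,ds+\beta\langle u,dz\rangle$. This covector does not vanish on the limit space, a contradiction.

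\emph{Property \textup{(G3)}.} Suppose that there are functions $\eps_i$, levels $t_i\in[t_0,2t_0]$ with $\eps_i(2t_i)\to0$, and non-constant trajectories $\gamma_i$ in the corresponding level sets, with endpoints on $A$ and $\A(\gamma_i)\le0$. Parametrize them so that $\lambda(\dot\gamma_i)=1$. Their durations are then at most $2\max|f|$, the maximum being taken over $W_{3t_0}\cup T$.

Put $T_i=T(t_0,\eps_i(2t_i))$. Outside $T_i$, the path $\gamma_i$ is a trajectory in $\Sigma_{t_i}$ of the fixed vector field $R=X_H/\lambda(X_H)$. By (G3) for $H$, the path $\gamma_i$ meets $T_i$. By Lemma~\ref{lem:local} and (P2), it also passes through a point $x_i\notin T$. No limit point of the $x_i$ lies on $Y$: otherwise we would have $s(x_i)=t_i\ge t_0$ and $h(x_i)\to0$ along a subsequence, and so $x_i\in T$.

Consider the maximal time intervals that $\gamma_i$ spends outside $T_i$. Mark those that contain the initial time, the final time, or a chosen time at which $\gamma_i$ passes through $x_i$. This cuts $\gamma_i$ into at most three marked arcs and at most four other arcs. The action of $\gamma_i$ is the sum over these arcs of
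\[
\int\lambda-f(\text{end})+f(\text{start}).
\]
An unmarked arc has both endpoints in $T_i$. Since $\max_{T_i}|f|\to0$ and $\lambda(\dot\gamma_i)>0$, it contributes at least $-o(1)$. Along a subsequence, the marked arcs converge to trajectories of $R$ with endpoints on $A$, and their contributions converge to the actions of these limits. By (G3) for $H$, these actions are non-negative. The arc through $x_i$ has an endpoint in $T_i$, so its limit contains a point of $Y$ and a point outside $Y$. This limit is non-constant, so it has positive action. Hence $\A(\gamma_i)>0$ for some $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
Choose $\eps$ as above with $\eps(2^{2-j})\le\delta(2^{-j})$ for all $j\ge4$. By Proposition~\ref{prop:step}, the function $\min(8H',1)$ is a convex gauge for $A^{\le d}$.
\end{proof}

\section{Cylindrical ends and uniqueness}\label{sec:ends}

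A convex gauge for $A$ gives a Liouville field on the complement of $A$ whose backward trajectories all tend to $A$, but possibly in finite time. We construct a second Liouville field that is complete, and then combine the two.

\subsection{A telescope lemma}

The argument in this subsection is the symplectic version of Mazur's trick, due to Eliashberg and Gromov \cite[Proposition~2.2.A]{EG}; see also \cite{EOY}.

Let $X$ be an exact symplectic manifold without boundary, and let $Q\subset X$ be compact. An exact symplectic embedding $\psi:X\to X$ is \textbf{trivial relative to $Q$} if, for every compact $K\subset X$, there is a smooth path of exact symplectic embeddings $\psi_\tau:X\to X$, all fixing $Q$ pointwise, with $\psi_0=\Id$ and $\psi_1=\psi$ on $K$.

\begin{lemma}\label{lem:telescope}
Let $i:X\to X'$ and $j:X'\to X$ be exact symplectic embeddings. Assume that $j\circ i$ is trivial relative to $Q$ and that $i\circ j$ is trivial relative to $i(Q)$. Then there exists an exact symplectomorphism $X\to X'$ that agrees with $i$ on $Q$.
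\end{lemma}
\begin{proof}
Let $\Gamma$ and $\Gamma'$ be the groups of compactly supported Hamiltonian diffeomorphisms that fix $Q$ and $i(Q)$ pointwise. A path of exact embeddings is generated by Hamiltonians on its images. Cutting these off outside the trace of $K\cup Q$, we see that $ji$ agrees on any compact set $K$ with an element of $\Gamma$.

Let $u=g'ig\in\Gamma'i\Gamma$ and let $K\subset X$ be compact. Choose $g_1\in\Gamma$ that agrees with $ji$ on $g(K)$. Then $w=g^{-1}g_1^{-1}j(g')^{-1}$ lies in $\Gamma j\Gamma'$ and satisfies $wu=\Id$ on $K$. The same holds with the roles of $X$ and $X'$ exchanged.

Starting from $u_1=i$, we can therefore choose maps $u_n\in\Gamma'i\Gamma$ and $w_n\in\Gamma j\Gamma'$, and compact exhaustions $K_n$ of $X$ and $K'_n$ of $X'$, such that
\[
w_nu_n=\Id\text{ on }K_n,\quad u_n(K_n)\subset K'_n,\quad u_{n+1}w_n=\Id\text{ on }K'_n,\quad w_n(K'_n)\subset K_{n+1}.
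\]
Then $u_{n+1}=u_n$ on $K_n$ and $w_{n+1}=w_n$ on $K'_n$. The limits are mutually inverse symplectomorphisms. They are exact, because exactness can be tested on loops. Every $u_n$ agrees with $i$ on $Q$.
\end{proof}

\subsection{A Liouville form that vanishes along $A$}

We keep the setting of Section~\ref{sec:gauges}.

\begin{lemma}\label{lem:whitney}
There exist a neighbourhood $V$ of $A$ and an admissible form $\lambda_*$ on $V\setminus A$ such that, for every $y\in A$, we have $|\lambda_*(x)|=O(\dist(x,y))$ as $x\to y$.
\end{lemma}
\begin{proof}
We use Whitney's extension construction. Fix a Riemannian metric, put $\rho=\dist(\cdot,A)$, and let $V$ be small. Take a partition of unity $\{\chi_j\}$ on $V\setminus A$ with bounded multiplicity, with $|d\chi_j|\le C/\rho$, and such that $\supp\chi_j$ has diameter at most half its distance to $A$. Let $a_j\in A$ be a point nearest to $\supp\chi_j$. Put
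\[
F_j(x)=-f_0(a_j)-\int_{a_j}^x\lambda_0,\qquad\lambda_*=\lambda_0+d\Bigl(\sum_j\chi_jF_j\Bigr),
\]
where the integral is along the shortest geodesic.

The form $\lambda_0+dF_j$ vanishes at $a_j$, so it is $O(\rho)$ on $\supp\chi_j$, uniformly in $j$. For $x\in\supp\chi_j\cap\supp\chi_l$ near $y$, Stokes' formula and Lemma~\ref{lem:secants}(3) give
\[
F_l(x)-F_j(x)=S(a_j,a_l)+O(\rho(x)^2)=O\bigl(\rho(x)\dist(x,y)\bigr).
\]
The estimate now follows from $\lambda_*=\sum_j\chi_j(\lambda_0+dF_j)+\sum_j(F_j-F_l)\,d\chi_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:existence}}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
By Proposition~\ref{prop:subanalytic} in case (a), and by Proposition~\ref{prop:conicalregular} below in case (b), $A$ is $\w$-regular. This is the only property of $A$ that we use.

Theorem~\ref{thm:gauge} gives a convex gauge $H$ for $A$. Take $t$ so small that $W=W_t$ lies in the given neighbourhood, and put $\lambda=\lambda^t$ and $\Sigma=\partial W$. Let $X=\widehat W\setminus A$, and let $X'=\R\times\Sigma$ be the symplectization of $\Sigma$.

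By interpolation, we obtain two forms $\mu,\mu_*$ on $X$. Both are admissible on $W\setminus A$, and both equal $\lambda$ on an end $[-\epsilon,\infty)\times\Sigma$. The first is made from the forms $\lambda^u$ and satisfies $\mu(X_H)>0$ on $W\setminus A$. The second equals $\lambda_*$ near $A$. Let $Z,Z_*$ be their Liouville fields.

The field $Z$ is forward complete, and each of its trajectories crosses $\Sigma$ exactly once. Sending $\Phi_Z^r(x)$ to $(r,x)$, for $x\in\Sigma$, defines an exact symplectic embedding $i:X\to X'$.

The field $Z_*$ is complete. Indeed, it is bounded on $W\setminus A$, so a trajectory that ceases to exist in finite time converges to some $y\in A$. Lemma~\ref{lem:whitney} and Gr\"onwall's inequality exclude this. Each trajectory crosses $\Sigma$ at most once, so $j(r,x)=\Phi^r_{Z_*}(x)$ defines an exact symplectic embedding $j:X'\to X$.

Let $Q=[-\epsilon,\epsilon]\times\Sigma$. The maps $\Phi_{Z_*}^{-\tau}\circ\Phi_Z^\tau$, for $\tau\ge0$, are exact symplectic embeddings of $X$ that fix $Q$. On any compact set they equal $j\circ i$ for large $\tau$. So $j\circ i$ is trivial relative to $Q$. The map $i\circ j$ is the identity on $[-\epsilon,\infty)\times\Sigma$. Conjugating it by translations gives a path of exact embeddings that are the identity on $[-\epsilon-\tau,\infty)\times\Sigma$. So $i\circ j$ is trivial relative to $Q$ too.

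Lemma~\ref{lem:telescope} gives an exact symplectomorphism $\Psi:X\to X'$ that is the identity on $Q$. Comparing the components of the complement of $\Sigma$, we see that $\Psi(W\setminus A)=(-\infty,0]\times\Sigma$. Write $\Psi^*(e^r\lambda|_\Sigma)=\lambda+dF$. Then $F$ is locally constant near $\Sigma$. Each component of $X$ contains exactly one component of $\Sigma$, so we can take $F=0$ near $\Sigma$. Thus $A$ is a generalized skeleton.

Finally, $W$ deformation retracts along the cylinder onto arbitrarily small neighbourhoods of $A$. Since $A$ is compact and locally contractible, it is a retract of a neighbourhood. Near $A$, this retraction is homotopic in $W$ to the identity, relative to $A$, along short geodesics. So $W$ deformation retracts onto $A$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniqueness}}

\begin{proof}[Proof of Theorem~\ref{thm:uniqueness}]
Write $W_0^r=A_0\cup\bigl((-\infty,r]\times\partial W_0\bigr)$. Cut off the function $F$ of Definition~\ref{def:skeleton} inside $W_0^r$. This gives a smooth form $\lambda_0^r$ on $\widehat W_0$, differing from $\lambda_0$ by an exact form, for which $\widehat W_0$ is the completion of $W_0^r$.

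Choose $r$ such that $G$ is defined near $W_0^r$. By adding to $\lambda_1$ the differential of a compactly supported function, we obtain a form $\lambda_1'$ with $G^*\lambda_1'=\lambda_0^r$ near $W_0^r$. Its Liouville field is complete. So $G|_{W_0^r}$ extends to an exact symplectic embedding $i:\widehat W_0\to\widehat W_1$ that intertwines the Liouville flows of $\lambda_0^r$ and $\lambda_1'$. In the same way, we obtain $j:\widehat W_1\to\widehat W_0$ that agrees with $G^{-1}$ near $A_1$.

The map $j\circ i$ is the identity on some $W_0^{r'}$. Let $\Phi^\tau$ be the Liouville flow of $\lambda_0^{r'}$. For $\tau\ge0$, the exact embedding $\Phi^\tau\circ j\circ i\circ\Phi^{-\tau}$ is the identity on $\Phi^\tau(W_0^{r'})$. These sets contain $W_0^{r'}$ and exhaust $\widehat W_0$. So $j\circ i$ is trivial relative to every small compact neighbourhood of $A_0$. The same argument applies to $i\circ j$, and Lemma~\ref{lem:telescope} finishes the proof.
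\end{proof}

\section{Stratified subspaces with conical fibers}\label{sec:conical}

A stratified subspace $A$ is \emph{smoothly locally trivial with conical fibers} if every point of every stratum $Y$ has a \emph{conical chart}. This is a chart $(x,u)\in\R^d\times\R^{2n-d}$ in which $Y=\{u=0\}$ and every other stratum is the product of $\R^d$ with a set invariant under multiplication by $(0,1]$. Such subspaces are Whitney (B) regular \cite[Section~2.2]{KTZ}.

The Zariski tangent $T_y^ZA$ is the common kernel of the differentials at $y$ of the smooth functions that vanish on $A$. The subspace is \emph{strongly coisotropic} if all $T_y^ZA$ are coisotropic and $(T_y^ZA)^\w\subset T_yY$ whenever $y$ lies in a non-closed stratum $Y$.

In this section, $A$ is compact, isotropic, and smoothly locally trivial with conical fibers. We fix a Riemannian metric on $M$.

\subsection{Null primitives}

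A primitive of $\w$ is \textbf{null} if it vanishes on all strata. By Lemma~\ref{lem:potentials}, two null primitives differ near $A$ by $dF$ with $F|_A=0$. We interpolate between them using these functions $F$.

In a conical chart, put
\[
\ell_j(x,u)=\w_{(x,0)}(\partial_{x_j},u).
\]
If $(x,u)\in A$, then $\partial_{x_j}$ and $u$ are tangent to the stratum through $(x,tu)$, which is isotropic. Letting $t\to0$, we see that $\ell_j$ vanishes on $A$. Along $Y$ we have $X_{\ell_j}=-\partial_{x_j}$, and the $d\ell_j$ form a basis of the annihilator of $TY^\w$.

The next lemma uses the homotopy operator of the Euler field, as in \cite{Gi,Me}.

\begin{lemma}\label{lem:null}
Near $Y=A^d$ there exists a null primitive $\lambda_d$ whose Liouville field $Z_d$ vanishes on $Y$, and whose linearization $L$ along $Y$ satisfies, modulo $TY$,
\[
L\xi\equiv\tfrac12\xi\ \text{ for }\xi\in TY^\w,\qquad L\xi\equiv\xi\ \text{ for }\xi\in(TY^\w)^\perp.
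\]
In particular, $\langle\nabla_\xi Z_d,\xi\rangle\ge\frac12|\xi|^2$ for $\xi\perp TY$.
\end{lemma}
\begin{proof}
In a conical chart, put
\[
\lambda_{(x,u)}(\zeta)=\int_0^1\w_{(x,tu)}(u,\zeta_x+t\zeta_u)\,dt.
\]
This is a null primitive that vanishes at points of $Y$. Its linearization satisfies $\w(L\xi,\zeta)=\w(\xi_u,\zeta_x+\frac12\zeta_u)$. Taking $\zeta\in TY$ shows that $L\xi-\xi\in TY^\w$ for all $\xi$. Taking $\xi,\zeta\in TY^\w$ gives the first congruence.

Now add $d(\sum_j\ell_jm_j)$, where the $m_j$ are linear in $u$. The primitive stays null. Modulo $TY$, the map $L$ changes by $-\sum_jd\ell_j\otimes X_{m_j}$, and along $Y$ the $X_{m_j}$ are arbitrary sections of $TY^\w$. So we can achieve the second congruence while keeping the first.

The functions $F$ relating two such local primitives vanish to second order along $Y$. Interpolation therefore combines the linearizations convexly, and preserves both congruences.
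\end{proof}

\begin{proposition}\label{prop:conicalregular}
$A$ is $\w$-regular.
\end{proposition}
\begin{proof}
The pairs $(\lambda_d,0)$ are local potentials. Work in a conical chart centred at $y\in A^d$. Since the $\ell_j$ vanish on $A$, differences of points of $A$ lie in $(T_yY)^\w$. Since $Z_d(c)=0$, we obtain
\[
S(a,b)=\int_{[a,b]}\iota_{Z_d}\w=\w_y\Bigl(L_y\Bigl(\frac{a+b}2-c\Bigr),\,b-a\Bigr)+o(N)=D+o(N).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:conical}}

Assume now that $A$ is strongly coisotropic. If $F|_A=0$, then $X_F$ lies in $(T^ZA)^\w$, so it is tangent to all non-closed strata. Comparing with $\lambda_d$, we see that the same is true for the Liouville field of any null primitive.

We say that a vector field $Z$ is \textbf{$\kappa$-repelling} on a subset of $A$ if, at every point of that subset, it is tangent to the stratum and satisfies $\langle\nabla_\xi Z,\xi\rangle\ge\kappa$ for all unit vectors $\xi$ normal to the stratum. By Whitney (A) regularity, the unit normals to the strata form a closed set. So if this inequality holds strictly at a point, it holds at nearby points of $A$.

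\begin{lemma}\label{lem:gluing}
Let $Y\subset A$ be a closed submanifold of an open set $M'\subset M$, and put $r=\dist(\cdot,Y)$. Let $\lambda^-$ and $\lambda^+$ be null primitives near $Y$ and near $(A\cap M')\setminus Y$ respectively. Assume that their Liouville fields $Z^\pm$ are $\kappa$-repelling, and are $O(r)$ on $A$ near each point of $Y$. Let $\kappa'<\kappa$. Then there exists a null primitive near $A\cap M'$ that equals $\lambda^-$ near $Y$ and $\lambda^+$ outside any given neighbourhood of $Y$, and whose Liouville field is $\kappa'$-repelling. At points of $A$, this field is a convex combination of $Z^-$ and $Z^+$.
\end{lemma}
\begin{proof}
Write $\lambda^--\lambda^+=dF$ with $F|_A=0$. Take $\lambda^++d(\chi F)$, where $\chi$ is a cut-off function equal to $1$ near $Y$. Its Liouville field is
\[
Z=\chi Z^-+(1-\chi)Z^+-FX_\chi.
\]
On $A$ the last term vanishes, and $\nabla Z$ differs from $\chi\nabla Z^-+(1-\chi)\nabla Z^+$ by $O(|d\chi||Z^--Z^+|)=O(r|d\chi|)$. So it suffices to make $r|d\chi|$ smaller than a given positive continuous function on $M'$.

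Take $\chi=1-\prod_j(1-b_j\,c_j(r))$. Here $\{b_j\}$ is a locally finite family of compactly supported bump functions such that the interiors of the sets $\{b_j=1\}$ cover $Y$. Each $c_j$ equals $1$ near $0$, and has sufficiently small support and sufficiently small $\sup|rc_j'(r)|$. Such $c_j$ exist because $\int_0^1dr/r$ diverges.
\end{proof}

For a function $g$ near $A$, let $\Crit g$ be the set of critical points of its restrictions to the strata. This set is closed, by Whitney (A) regularity.

\begin{lemma}\label{lem:morse}
There exists a smooth function $g$ near $A$ such that $\Crit g$ is finite and the following holds for each $y\in\Crit g$. The point $y$ is a non-degenerate critical point of $g$. Near $y$ there is a null primitive $\lambda_y$ whose Liouville field $Z_y$ vanishes at $y$, is $\frac13$-repelling, and satisfies $dg(Z_y)\ge c\dist(\cdot,y)^2$ for some $c>0$.
\end{lemma}
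\begin{proof}
Suppose that $g$ has been constructed near $A^{<d}$, with $\Crit g\subset A^{<d}$. Choose a Morse function $g_0$ on $A^d$ that agrees with $g$ near $A^{<d}$. It has finitely many critical points. At such a point $y$, take a conical chart centred at $y$ in which the vectors $\partial_{u_i}$ at $y$ are orthonormal and normal to $A^d$. Put
\[
\lambda_y=\lambda_d+\nu\,d\Bigl(\sum_j\frac{\partial g_0}{\partial x_j}\,\ell_j\Bigr).
\]
On $A^d$, the field $Z_y$ is $\nu$ times the coordinate gradient of $g_0$. The other strata near $y$ are non-closed, so $Z_y$ is tangent to them too. For small $\nu>0$, near $y$, the field is $\frac13$-repelling and satisfies
\[
Z_y(|u|^2)\ge\tfrac12|u|^2,\qquad Z_y(g_0(x))\ge c'|x|^2-C|x||u|,
\]
with $c'>0$. So $g=g_0(x)+B|u|^2$ has the required properties near $y$ when $B$ is large.

Extend $g$ to a neighbourhood of $A^{\le d}$, keeping these models, the values $g_0$ on $A^d$, and the old function near $A^{<d}$. The fields $Z_y$ show that the points of $\Crit g\cap A^{\le d}$ are isolated in $\Crit g$. Since $\Crit g$ is closed, it has no other points after we shrink the neighbourhood.
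\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conical}]
Take $g$ from Lemma~\ref{lem:morse} and put $A_\circ=A\setminus\Crit g$.

\emph{A slow repelling field.} We claim that, for every $d$, every $\kappa<\frac12$, and every positive continuous function $v$ on $A_\circ\cap A^{\ge d}$, there is a null primitive near this set whose Liouville field is $\kappa$-repelling and has length at most $v$ on the set. We use descending induction on $d$. Choose $\kappa<\kappa_1<\frac12$. Take $\lambda^+$ from the case $d+1$, with constant $\kappa_1$ and bound $\min(v,\dist(\cdot,A^d))$. Take $\lambda^-=\lambda_d$, on a neighbourhood of $Y=A_\circ\cap A^d$ that avoids the closed strata of higher dimension, and in which $Z_d$ is $\kappa_1$-repelling with $|Z_d|\le v$ on $A$. Lemma~\ref{lem:gluing}, applied in $M'=M\setminus(A^{<d}\cup\Crit g)$, proves the claim.

\emph{A gradient-like field.} Near each point of $A_\circ$, one of the functions $\pm\ell_j$ has a Hamiltonian field on which $dg>0$. This function vanishes on $A$, and its field is tangent to the strata near the point. Let $K$ be a locally finite sum of such functions, multiplied by bump functions and by small positive constants. On $A_\circ$, the field $X_K$ is the corresponding positive combination of their fields. So we can arrange that on $A_\circ$ the field $X_K$ is tangent to the strata and satisfies
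\[
dg(X_K)>0,\qquad|\nabla X_K|\le\tfrac1{12},\qquad|X_K|\le\dist(\cdot,\Crit g).
\]
Take $\lambda_\circ$ from the claim, with $d=0$ and $\kappa=\frac5{12}$. Choose the bound $v\le\dist(\cdot,\Crit g)$ so small that $v|dg|<dg(X_K)$. Then the Liouville field of $\lambda_\circ-dK$ is $\frac13$-repelling, and $dg$ is positive on it along $A_\circ$.

Glue $\lambda_\circ-dK$ to the forms $\lambda_y$ by Lemma~\ref{lem:gluing}, with $Y=\Crit g$. We obtain a null primitive $\lambda$ near $A$. Its Liouville field $Z$ is $\frac14$-repelling, and $g$ is a Lyapunov function for $Z$ near $A$.

\emph{The skeleton.} The field $Z$ is tangent to the strata, so its flow preserves $A$. Put $\rho=\dist(\cdot,A)$. For $x\notin A$ near $A$, write $x=\exp_a(\rho(x)\xi)$, where $a\in A$ is a nearest point. Then $\xi$ is a unit normal to the stratum of $a$. By the first variation formula,
\[
\frac{d}{dt}\Big|_{t=0}\dist(\Phi_Z^tx,\Phi_Z^ta)=\rho(x)\langle\nabla_\xi Z,\xi\rangle+O(\rho(x)^2)\ge\tfrac15\rho(x).
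\]
Since $\Phi_Z^{-t}a\in A$, it follows that $\rho(\Phi_Z^{-t}x)\le e^{-t/5}\rho(x)$ for $t\ge0$. For small $\delta$, smooth $\rho$ on $\{\delta\le\rho\le3\delta\}$ by Remark~\ref{rem:standard}(2), keeping its derivative along $Z$ positive. The level set at $2\delta$ bounds a Liouville domain $W$ around $A$. Its skeleton is $A$, and it is Weinstein because $g$ is a Lyapunov function.
\end{proof}

\subsection{A conical Lagrangian that is not a skeleton}

\begin{example}\label{ex:triangles}
Let $L_1,L_2,L_3\subset\R^4$ be pairwise transverse Lagrangian planes. In each plane take two small triangles with a vertex at $0$, otherwise disjoint, whose four edges at $0$ span distinct lines. Let $C$ be the union of the six triangles, stratified by their faces. Let $Q:\R^4\to\R^4$ be a homogeneous quadratic map with $Q(L_i)\subset L_i$. Put $\psi=\Id+Q$ and $A=\psi(C)$. Then $A$ is Lagrangian and smoothly locally trivial with conical fibers. We claim that for generic $Q$ it is not the skeleton of any smooth Liouville form for the standard symplectic form.

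Suppose that the flow of a Liouville field $Z$ preserves $A$. Then it fixes $0$ and preserves the curved triangles and their edges. The linear part of $Z$ is scalar on each $L_i$, so it is scalar, and it equals $\frac12\E$, where $\E$ is the Euler field. Hence $Z=\frac12\E+X_F$, where $F$ vanishes on $A$ and $F=O(|x|^3)$. The cubic Taylor term $F_3$ vanishes on the three planes. The quadratic part of $\psi^*Z$ is $X_{F_3}-\frac12Q$, and it is tangent to four lines in each $L_i$. A binary cubic that vanishes on four lines is zero, so
\[
\det\nolimits_{L_i}\bigl(x,Q(x)\bigr)=2\det\nolimits_{L_i}\bigl(x,X_{F_3}(x)\bigr)\qquad\text{for }x\in L_i,\ i=1,2,3.
\]
Three skew lines in projective $3$-space impose independent conditions on quadrics and on cubics. So the left side ranges over the $12$-dimensional space of triples of binary cubics, while $F_3$ ranges over a space of dimension $20-12=8$. For generic $Q$ there is no solution.
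\end{example}

\section{Ribbons for subanalytic Legendrians}\label{sec:ribbons}

\begin{proof}[Proof of Theorem~\ref{thm:ribbon}]
We first embed a neighbourhood of $\Lambda$ in a contactization. Let $\Phi^\tau$ be the Reeb flow. For small $\tau_0>0$, the set
\[
\{(x,\tau)\in\Lambda\times[-\tau_0,\tau_0]:\Phi^\tau x\in\Lambda\}
\]
is compact and subanalytic. Along a subanalytic path in it, $0=\alpha\bigl(\frac{d}{ds}\Phi^{\tau(s)}x(s)\bigr)=\dot\tau$ almost everywhere. So $\tau$ takes finitely many values on this set. Hence there is $\eta>0$ such that $\Phi^\tau(\Lambda)\cap\Lambda=\emptyset$ for $0<|\tau|\le2\eta$.

Choose an open neighbourhood $O$ of $\Lambda$, inside the given one, with $\Phi^\tau(O)\cap O=\emptyset$ for $\eta\le|\tau|\le2\eta$. The relation $x\sim\Phi^\tau x$ for $|\tau|<\eta$ is then a closed equivalence relation on $O$, and the time $\tau$ between equivalent points is unique. The quotient $M$ is a real analytic manifold, and $d\alpha$ descends to an analytic symplectic form on it. A partition of unity on $M$ gives a smooth $z:O\to\R$ with $z(\Phi^\tau x)=z(x)+\tau$ for equivalent points. This identifies $O$ with an open subset of $M\times\R$, in which $\alpha=dz+\lambda_0$ for a form $\lambda_0$ on $M$.

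The set $\Lambda$ projects homeomorphically onto a compact subanalytic isotropic set $A\subset M$. It is the graph of a continuous function $-f_0$ on $A$. Since $\alpha$ vanishes along subanalytic paths in $\Lambda$, the pair $(\lambda_0,f_0)$ is a potential for every subanalytic stratification of $A$. By Proposition~\ref{prop:subanalytic} and Theorem~\ref{thm:gauge}, there is a convex gauge $H$ for $A$ with respect to this potential.

Interpolate the forms $\lambda^u$, each used in a thin shell around $\Sigma_u$. This gives an admissible form $\mu=\lambda_0+dF$ on $W_t\setminus A$ with $\mu(X_H)>0$. The sizes of the $\lambda^u$ tend to zero, so for thin enough shells $f_0+F$ tends to zero at $A$. Thus $F$ extends continuously to $W_t$, with $F=-f_0$ on $A$. For small $t$, the graph $R$ of $F$ lies in $O$ and contains $\Lambda$.

On $R\setminus\Lambda$ the form $\alpha$ restricts to $\mu$. Its Liouville field satisfies $dH(Z)>0$, which gives (1) and (2). For (3), replace $\mu$ on $W_u$ by $\lambda^u$, interpolating by a function of $H$ just above $\Sigma_u$. The graph of the new function is a smooth hypersurface, and it is Weinstein by Remark~\ref{rem:standard}(1). As $u\to0$, the modified part lies in arbitrarily small neighbourhoods of $\Lambda$, because $W_u$ shrinks to $A$ and the sizes tend to zero.
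\end{proof}

\end{document}
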